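# Donaldson's conjecture for Fano threefolds of genus twelve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth prime Fano threefold of genus 12 is K-semistable. We also prove Donaldson's conjecture that such a threefold has a Kähler–Einstein metric if and only if its net of skew forms is GIT polystable. This gives an explicit criterion in terms of the singularities of a plane quartic. The main step expresses the CM line bundle as an effective boundary divisor whose coefficients are determined by lattices on anticanonical K3 surfaces.

## 1. Introduction

We work over $\mathbb C$. A *smooth $V_{22}$* is a smooth Fano threefold $X$ with $\operatorname{Pic}X=\mathbb ZK_X$ and $(-K_X)^3=22$. These form family 1.10. They are rational and have $b_3=0$. A *singular $V_{22}$* is a singular $\mathbb Q$-Fano threefold with a $\mathbb Q$-Gorenstein deformation to a smooth $V_{22}$.

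Let $V=\mathbb C^7$ and $N=\operatorname{Gr}(3,\Lambda^2V^*)$. For a net $\Pi\in N$, let $X_\Pi\subset\operatorname{Gr}(3,V)$ be the scheme of subspaces isotropic for all forms in $\Pi$. Let $N^\circ$ be the open set where $X_\Pi$ is smooth of dimension 3. By Mukai's theorem, the $X_\Pi$ with $\Pi\in N^\circ$ are exactly the smooth $V_{22}$.

### Previous results

- Tian [Ti] found smooth $V_{22}$ with finite automorphism group and no Kähler–Einstein metric.
- Donaldson [Do] proved that the Mukai–Umemura threefold is Kähler–Einstein. He conjectured that $X_\Pi$ is Kähler–Einstein exactly when $\Pi$ is polystable for $\mathrm{SL}(V)$.
- A general smooth $V_{22}$ is K-stable; see [ACC].
- Cheltsov–Shramov [CS] and Fujita [Fu] proved K-polystability for all smooth $V_{22}$ with a faithful $\mathbb G_m$-action.
- Denisova–Kaloghiros [DK] proved that general one-nodal $V_{22}$ are K-polystable.
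- Kaloghiros–Liu–Petracci–Zhao [KLPZ] determined the boundary components of the K-moduli stack. They record both Donaldson's conjecture and the K-semistability of all smooth $V_{22}$ as open.

Xu and Zhuang [XZ, Problem 10] ask whether every smooth Fano threefold of Picard rank one is K-semistable. After the work of Abban–Zhuang [AZ], the open cases were families 1.9 and 1.10.

### New results

**Theorem A.** *Let $\Pi\in N^\circ$.*

1. *$X_\Pi$ is K-semistable, and its K-polystable degeneration is smooth.*
2. *$X_\Pi$ is K-polystable, equivalently Kähler–Einstein, if and only if $\Pi$ is GIT polystable.*
3. *$X_\Pi$ is K-stable if and only if $\Pi$ is GIT stable.*

Mukai attaches a plane quartic $F_X$ to each smooth $V_{22}$. We recall its definition in §7.

**Theorem B.** *A smooth $V_{22}$ has a Kähler–Einstein metric if and only if one of the following holds.*

- *$F_X$ has at worst nodes and ordinary cusps. Then $X$ is K-stable.*
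- *$F_X$ is projectively equivalent to $(xz-y^2)(xz-cy^2)=0$ for some $c\in\mathbb C$. Then $X$ is K-polystable but not K-stable.*

One-nodal $V_{22}$ come in four types I–IV, recalled in §2. Both theorems rest on the following formula.

**Theorem C.** *Let $\pi:\mathcal X\to B$ be a flat projective morphism of smooth irreducible quasi-projective varieties whose fibres are smooth or one-nodal $V_{22}$. Let $\Delta_{\rm I},\dots,\Delta_{\rm IV}$ be the reduced divisors of nodal fibres of the four types. Then*
$$-\pi_*\big((-K_{\mathcal X/B})^4\big)=11\Delta_{\rm I}+7\Delta_{\rm II}+8\Delta_{\rm III}+19\Delta_{\rm IV}\quad\text{in }\operatorname{Pic}(B)_{\mathbb Q}.$$

We do not treat family 1.9, and we do not classify the singular K-polystable $V_{22}$.

### Method

Our argument follows the broad outline of the moduli continuity method, which is used by Cheltsov, Kaloghiros, Śmiech and Zhao [CKSZ] for family 3.11. They control K-semistable limits through Gram determinants of divisor classes on an anticanonical K3 surface. They then compute the CM line bundle in order to compare with GIT.

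In their case the unwanted limits can be excluded. For $V_{22}$, all four nodal types occur in the K-moduli space. Gram determinants also appear in our argument, where they *compute* the CM line bundle: a nodal type whose lattice has determinant $-d$ contributes $44-d$. These four numbers are positive. Since K-semistable fillings minimize the CM degree, a family with a smooth filling cannot also have a singular K-semistable filling.

The proof of Theorem C spreads out a decomposition of the diagonal, in the manner of Bloch–Srinivas. Discriminants and CM minimization are also combined, for hypersurfaces, in [Q].

## 2. Results used

Chow groups have rational coefficients. A *family* is a flat projective $\mathbb Q$-Gorenstein family $\pi:\mathcal X\to B$ of klt Fano threefolds over a smooth base. We write $L=-K_{\mathcal X/B}$, and use the same letter on fibres.

If $rL$ is Cartier, there is a Knudsen–Mumford expansion $\det\pi_*\mathcal O(krL)=\bigotimes_{i\le4}M_i^{\binom ki}$. The CM $\mathbb Q$-line bundle is $\lambda=M_4^{-1/r^4}$. It is compatible with base change and isomorphisms of families, and $c_1(\lambda)=-\pi_*(L^4)$.

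**(M) Mukai's theorem** ([Mu], [BKM, Theorem 1.1], [Ku, Proposition 5.1]). The map $\Pi\mapsto X_\Pi$ is a bijection from $\mathrm{SL}(V)$-orbits in $N^\circ$ to isomorphism classes of smooth $V_{22}$. The model is canonical, so $\operatorname{Aut}X_\Pi$ is the stabilizer of $\Pi$ in $\mathrm{PGL}(V)$. Every family of smooth $V_{22}$ is, locally on the base, pulled back from $N^\circ$.

**(P) One-nodal $V_{22}$** ([Pr, Theorem 1.2]). A $V_{22}$ whose only singularity is one node has a projective small resolution $Y$ of one of the following types.

- I: the blowup of $\mathbb P^3$ along a smooth rational quintic.
- II: the blowup of a smooth quadric threefold along a smooth rational quintic.
- III: the blowup of the smooth quintic del Pezzo threefold along a smooth rational quartic.
- IV: the projectivization of a rank 2 bundle on $\mathbb P^2$ with $c_1=0$ and $c_2=4$.

**(N) Deformations** ([Na]). A nodal Fano threefold has unobstructed deformations and no local-to-global obstructions. Its versal family therefore has smooth base and smooth total space.

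**(D) The diagonal** ([GG]). The rational Chow motive of a smooth Fano threefold with $b_3=0$ is a sum of Lefschetz motives. Hence, for a smooth $V_{22}$, the cycle class map of $X\times X$ is injective, and
$$[\mathrm{diag}]=\tfrac1{22}\sum_{a+b=3}L_1^aL_2^b\quad\text{in }\mathrm{CH}^3(X\times X).$$
Here $L_i$ is the pullback of $L$ from the $i$-th factor.

**(K) K-stability** (see [Xu]).

1. K-semistability is open, and K-semistable Fano threefolds of fixed volume are bounded.
2. A K-semistable family over a punctured curve has a K-semistable filling after a finite base change [LXZ].
3. A K-semistable Fano variety has a special test configuration with K-polystable central fibre. This fibre is unique up to isomorphism [LWX, Theorem 1.3].
4. If a special test configuration of a K-semistable Fano variety has Futaki invariant zero, then its central fibre is K-semistable [LWX, Lemma 3.1].
5. K-stability is equivalent to K-polystability together with finiteness of the automorphism group. A Fano manifold is Kähler–Einstein if and only if it is K-polystable (Chen–Donaldson–Sun, Tian, Berman).

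**(B) The boundary** ([KLPZ, Theorem 1.1 and the consequence stated after Theorem 1.2]). The reduced stack $\mathcal M^K$ of K-semistable $V_{22}$ is smooth. Every singular K-semistable $V_{22}$ is a degeneration of one-nodal $V_{22}$.

Statement (B) comes from a recent preprint. It is used only to construct the section in Proposition 5.1. Theorem C does not depend on it.

## 3. The K3 lattice of a one-nodal threefold

Let $X$ be a one-nodal $V_{22}$ with node $p$. Let $g:Y\to X$ be the small resolution in (P), with exceptional curve $C$. On $\operatorname{Cl}X=\operatorname{Pic}Y\cong\mathbb Z^2$ put
$$\langle D,D'\rangle=L\cdot D\cdot D'.$$
This is the intersection form on a general anticanonical K3 surface. Denote its determinant by $-d(X)$.

In types I–III we use the basis given by the pulled-back hyperplane class and the exceptional divisor. In type IV we use the pulled-back line class $h$ and the tautological class $\xi$, for which $L=3h+2\xi$ and $\xi^2=-4h^2$. The result is as follows.

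| Type | I | II | III | IV |
|---|---|---|---|---|
| Gram matrix | $\begin{pmatrix}4&5\\5&-2\end{pmatrix}$ | $\begin{pmatrix}6&5\\5&-2\end{pmatrix}$ | $\begin{pmatrix}10&4\\4&-2\end{pmatrix}$ | $\begin{pmatrix}2&3\\3&-8\end{pmatrix}$ |
| $d$ | 33 | 37 | 36 | 25 |
| $44-d$ | 11 | 7 | 8 | 19 |

In all cases $Y$ has Betti numbers $1,0,2,0,2,0,1$, and $H^2(Y,\mathbb Z)=\operatorname{Pic}Y$.

**Lemma 3.1.** *Suppose $X$ is a fibre of a family over a curve, with smooth total space $\mathcal X$ and general fibre a smooth $V_{22}$.*

1. *There is a $\mathbb Q$-Weil divisor $P$ on $X$ such that*
$$L^2\cdot P=0,\qquad\langle P,P\rangle=-\frac{d(X)}{22},\qquad(P\cdot P)_{\mathcal X}=1.$$
*The last number is the self-intersection of a compact 2-cycle in the fourfold $\mathcal X$.*
2. *The cycles $[X],\,L,\,P,\,L^2,\,[\mathrm{pt}]$ form a basis of $H_*(X,\mathbb Q)$.*
3. *$H^q(X,\Omega^1_X)=0$ for $q\ne1$, and $c_1(L)$ is a basis of $H^1(X,\Omega^1_X)$.*

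*Proof.* (1) We first find $D\in\operatorname{Pic}Y$ with $D\cdot C=1$.

Let $X_t$ be a nearby smooth fibre, with vanishing sphere $S^3$. Then $Y\setminus C$ is diffeomorphic to $X_t\setminus S^3$. We have $H^3(X_t,\mathbb Z)=0$, because $b_3=0$ and a smooth projective rational variety has no torsion in $H^3$. So the map
$$H^2(X_t\setminus S^3,\mathbb Z)\to H^3(X_t,X_t\setminus S^3;\mathbb Z)=\mathbb Z$$
is onto. Thus some integral class has degree one on a small 2-sphere normal to $S^3$.

This class extends to $Y$, since $C$ has real codimension 4. The 2-sphere lies in a tubular neighbourhood of $C$, so it is homologous to an integer multiple of $C$. Hence the class has degree $\pm1$ on $C$, which gives $D$.

The class $L$ is primitive because $L^3=22$, and $L\cdot C=0$. So $L,D$ is a basis of $\operatorname{Pic}Y$. Put
$$P=D-\frac{L^2\cdot D}{22}\,L.$$
The first two equalities follow.

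Since $\mathcal O_{\mathcal X}(X)|_X$ is trivial, the cycle $L\cap[X]$ has intersection zero in $\mathcal X$ with every 2-cycle on $X$. Thus $(P\cdot P)_{\mathcal X}=(D\cdot D)_{\mathcal X}$.

Let $\mu:\widetilde{\mathcal X}\to\mathcal X$ be the blowup of $p$. Let $E\cong\mathbb P^3$ be its exceptional divisor and $\Xi\subset E$ a plane, so that $\Xi^2=-1$ and $E^2\cdot\Xi=1$. The strict transform of $X$ is $\widetilde X=\mathrm{Bl}_CY$. It meets $E$ in a smooth quadric $Q$ and has normal bundle $\mathcal O(-2Q)$.

The pullback $\widetilde D$ of $D$ to $\widetilde X$ restricts to the class of a ruling on $Q$. Therefore, in $\widetilde{\mathcal X}$,
$$\widetilde D\cdot\widetilde D=-2(\widetilde D|_Q)^2=0,\qquad E^2\cdot\widetilde D=-1.$$
The second equality gives $\widetilde D=\mu^*D-\Xi$ in homology. The first then reads $(D\cdot D)_{\mathcal X}-1=0$.

(2) Topologically $X=Y/C$, and $[C]\neq0$ in $H_2(Y,\mathbb Q)$. So $X$ has Betti numbers $1,0,1,0,2,0,1$. The listed classes are independent by (1).

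(3) Near $p$ there is a resolution $0\to\mathcal O\to\mathcal O^4\to\Omega^1_X\to0$. So $\Omega_X^1$ has depth 2 at $p$. It is therefore reflexive and equals $g_*\Omega^1_Y$.

Analytically near $C$, the variety $Y$ is the total space of $\mathcal O_{\mathbb P^1}(-1)^2$. There $\Omega^1_Y$ is an extension of the pullback of $\mathcal O(1)^2$ by the pullback of $\mathcal O(-2)$. The direct image of the structure sheaf on $\mathbb P^1$ is $\bigoplus_{k\ge0}\operatorname{Sym}^k(\mathcal O(1)^2)$. It follows that $R^1g_*\Omega^1_Y$ has length at most one.

The map $H^1(Y,\Omega_Y^1)\to H^0(R^1g_*\Omega^1_Y)$ is nonzero on $c_1(D)$, because $D\cdot C=1$. Also $h^q(Y,\Omega^1_Y)=0,2,0,0$ for $q=0,1,2,3$. The Leray spectral sequence now gives $h^q(X,\Omega_X^1)=0,1,0,0$. Finally, $c_1(L)$ is nonzero because its pullback to $Y$ is nonzero. ∎

## 4. Proof of Theorem C

Put $n=\dim B$ and $\kappa=\pi_*(L^4)$. Let $c_i$ be the Chern classes of $T_{\mathcal X}-\pi^*T_B$, so $c_1=L$.

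Near a node, $\mathcal X$ has an analytic equation $x_1x_2-x_3x_4=f(b)$. Smoothness of $\mathcal X$ means $df\neq0$. Thus the critical scheme $\Sigma$ of $\pi$ maps isomorphically onto the smooth divisor $\Delta\subset B$ of singular fibres.

For a component $R$ of $\Delta$, let $d_R$ be the value of $d$ on its general fibre. By the table in §3, we must prove
$$-\kappa=\sum_{R\subset\Delta}(44-d_R)[R].\tag{1}$$

### Step 1. Riemann–Roch

The sequence $0\to\pi^*\Omega^1_B\to\Omega^1_{\mathcal X}\to\Omega^1_{\mathcal X/B}\to0$ stays exact on every fibre. So $\Omega^1_{\mathcal X/B}$ is flat over $B$.

The conclusion of Lemma 3.1(3) also holds for smooth fibres. By base change, the only nonzero direct image of $\Omega^1_{\mathcal X/B}$ is $R^1\pi_*$, and it is a line bundle trivialized by $c_1(L)$. Also $R\pi_*\mathcal O_{\mathcal X}=\mathcal O_B$.

Expanding in Chern classes gives the Libgober–Wood identity
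$$\Big[\big(\operatorname{ch}\Omega^1_{\mathcal X/B}-3\big)\operatorname{td}(T_{\mathcal X}-\pi^*T_B)\Big]_4=-\frac{c_1c_3+2c_4}{12}.$$
By Grothendieck–Riemann–Roch, this class pushes forward to zero. The Thom–Porteous formula for $\pi^*\Omega^1_B\to\Omega^1_{\mathcal X}$ gives $c_4=[\Sigma]$. Hence
$$\pi_*(Lc_3)=-2[\Delta].\tag{2}$$

### Step 2. An operator on relative correspondences

Let $\rho:W=\mathcal X\times_B\mathcal X\to B$ and $\mathcal X^\circ=\mathcal X\setminus\Sigma$. The diagonal $\iota:\mathcal X^\circ\to\mathcal X^\circ\times_B\mathcal X^\circ$ is a regular embedding of codimension 3. Since $\dim\Sigma\le n-1$, restriction followed by the Gysin map gives
$$\iota^*:\mathrm{CH}_{n+3}(W)\to\mathrm{CH}_n(\mathcal X^\circ)=\mathrm{CH}_n(\mathcal X).$$
Define $\Theta:\mathrm{CH}_{n+3}(W)\to\mathrm{CH}_{n-1}(B)$ by
$$\Theta(Z)=22\,\pi_*(L\cdot\iota^*Z)-\rho_*\big((L_1^3L_2+L_1^2L_2^2+L_1L_2^3)\cdot Z\big).$$

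Let $\Gamma$ be the relative diagonal, and put $\Gamma_0=\frac1{22}\sum_{a+b=3}L_1^aL_2^b\cap[W]$. The self-intersection formula gives $\iota^*\Gamma=c_3$. So by (2),
$$\Theta(\Gamma)=-44[\Delta]-3\kappa.$$

For $a+b=7$, the class $\rho_*(L_1^aL_2^b)=\pi_*(L^a)\,\pi_*(L^b)$ equals $22\kappa$ if $\{a,b\}=\{3,4\}$, and is zero otherwise. Also $\iota^*\Gamma_0=\frac4{22}L^3$. Hence $\Theta(\Gamma_0)=4\kappa-6\kappa=-2\kappa$, and
$$\Theta(\Gamma-\Gamma_0)=-44[\Delta]-\kappa.\tag{3}$$

### Step 3. Localization

The algebraic closure of $\mathbb C(B)$ is isomorphic to $\mathbb C$ as a field, and field extensions are injective on rational Chow groups. So (D) shows that $\Gamma-\Gamma_0$ vanishes on the generic fibre of $\rho$. By the localization sequence,
$$\Gamma-\Gamma_0=\sum_RZ_R\quad\text{in }\mathrm{CH}_{n+3}(W).\tag{4}$$
Here $R$ runs over finitely many prime divisors of $B$, which we take to include all components of $\Delta$. Each $Z_R$ is a cycle supported on $\rho^{-1}(R)$.

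The class $\Theta(Z_R)$ is supported on $R$. Take a general $b\in R$, put $X=\mathcal X_b$, and let $z$ be the fibre of $Z_R$ at $b$. It is a 4-cycle on $X\times X$. Compatibility of Gysin maps and proper pushforward with restriction to a fibre gives $\Theta(Z_R)=m_R[R]$, where
$$m_R=22\deg(L\cdot\iota^*z)-\deg\big((L_1^3L_2+L_1^2L_2^2+L_1L_2^3)\cdot z\big).\tag{5}$$

Both terms depend only on the class of $z$ in $H_8(X\times X,\mathbb Q)$. This is clear for the second. For the first, choose a smooth surface $S\in|kL|$ missing the singular locus of $X$. Then $k\deg(L\cdot\iota^*z)$ is the intersection number of $z$ with the diagonal copy of $S$, which is a compact submanifold of the smooth locus of $X\times X$.

Suppose $R\subset\Delta$. Lemma 3.1 applies to the family over a curve transverse to $R$ at $b$. By the Künneth formula,
$$[z]=x_1\,[X]\times L^2+x_2\,L\times L+x_3\,L^2\times[X]+y_1\,P\times L+y_2\,L\times P+e\,P\times P\tag{6}$$
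with rational coefficients. Substituting into (5) and using $L^2\cdot P=0$ gives
$$m_R=22\Big(22\sum x_i+e\langle P,P\rangle\Big)-22^2\sum x_i=-e\,d_R.$$
If $R\not\subset\Delta$, only the first three terms of (6) occur, and the same calculation gives $m_R=0$.

### Step 4. The coefficient $e$ equals 1

Let $R\subset\Delta$. Choose a smooth locally closed curve $T\subset B$ that is transverse to $R$ at $b$ and meets the divisors in (4) nowhere else. Then $\mathcal X_T$ is a smooth fourfold.

Restrict (4) to $T$ and push it forward to $\mathcal X_T\times\mathcal X_T$. This gives $\Gamma_T-\Gamma_{0,T}=z$. We intersect both sides with the compact cycle $P\times P$.

- The diagonal $\Gamma_T$ contributes $(P\cdot P)_{\mathcal X_T}=1$.
- The cycle $\Gamma_{0,T}$ contributes zero. It has the divisor $W_T$ as a factor. The line bundle of this divisor is pulled back from $T\times T$, so it is trivial on $X\times X$.
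- In (6), the first and third terms contribute zero for dimension reasons. The terms with a factor $L$ contribute zero because $\big((L\cap[X])\cdot P\big)_{\mathcal X_T}=0$. The last term contributes $e\,(P\cdot P)_{\mathcal X_T}^2=e$.

Thus $e=1$, and $\Theta(\Gamma-\Gamma_0)=-\sum_{R\subset\Delta}d_R[R]$. Comparing with (3) proves (1). ∎

*A check.* For a general pencil of quadric threefolds, the same argument applies with 54 in place of 22 and $\langle P,P\rangle=-\frac32$. Each of the five cones contributes $54(2-\frac32)=27$. The total, 135, agrees with the direct computation of $-L^4$ on a divisor of bidegree $(2,1)$ in $\mathbb P^4\times\mathbb P^1$.

## 5. Smooth fillings and K-semistable fillings

Let $\mathcal M$ be the reduced stack of those $V_{22}$ that are smooth, one-nodal or K-semistable. It is the union of two open substacks: $\mathcal M^K$, and the stack $\mathcal M_1$ of smooth or one-nodal $V_{22}$. No stability condition is imposed on $\mathcal M_1$.

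The stack $\mathcal M$ is of finite type by (M), (P) and (K1). It is irreducible by (M), and smooth by (N) and (B).

**Proposition 5.1.** *For some $k>0$ there is a section $\sigma\in H^0(\mathcal M,\lambda^k)$ that vanishes exactly at the singular threefolds.*

*Proof.* Choose $r$ such that $-rK_X$ is very ample for all $X\in\mathcal M$. Choosing projective frames of $H^0(-rK_X)$ gives the usual Hilbert scheme presentation $\mathcal M=[H/G]$. Here $G$ is a projective linear group, and $H$ is a smooth irreducible quasi-projective variety.

Let $H_1\subset H$ be the preimage of $\mathcal M_1$, and let $\Delta\subset H_1$ be the nodal divisor. By (N), the universal family over $H_1$ has smooth total space. By Theorem C, some power $\lambda^k$ has a section $\sigma$ on $H_1$ with divisor
$$k(11\Delta_{\rm I}+7\Delta_{\rm II}+8\Delta_{\rm III}+19\Delta_{\rm IV}).$$

By (B), the locus of singular fibres in $H$ is the closure $\overline\Delta$. Hence $H\setminus H_1\subset\overline\Delta\setminus\Delta$ has codimension at least 2. So $\sigma$ extends to $H$, and its zero set is $\overline\Delta$.

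For $h\notin\overline\Delta$, the function $g\mapsto g^{-1}\sigma(gh)/\sigma(h)$ is regular and nowhere zero on $G$. Since $G$ is connected and has no nontrivial characters, this function is constant, equal to 1. Thus $\sigma$ is invariant and descends to $\mathcal M$. ∎

The next lemma is the known minimization of the CM degree by K-semistable fillings; see [Xu21, Remark 7.9]. We include a proof, using basis-type divisors as in [BX], to have exactly the form we need.

**Lemma 5.2.** *Let $\mathcal X,\mathcal X'$ be families over a smooth pointed curve $(T,0)$, identified over $T\setminus0$, with CM bundles $\lambda,\lambda'$. Suppose $\mathcal X'_0$ is K-semistable. Then every nonzero rational section $s$ of $\lambda^k$, viewed also as a rational section of $\lambda'^k$, satisfies*
$$\operatorname{ord}_0^{\lambda'}(s)\le\operatorname{ord}_0^{\lambda}(s).$$

*Proof.* Work over $\mathcal O_{T,0}$, with uniformizer $t$. Fix $r$ such that $rL$ and $rL'$ are relatively very ample.

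For $m$ divisible by $r$, the modules $\Lambda_m=H^0(\mathcal X,mL)$ and $\Lambda'_m=H^0(\mathcal X',mL')$ are lattices in the same vector space, of dimension $n_m$. Their formation commutes with base change, by Kawamata–Viehweg vanishing. Choose a basis $s_i$ of $\Lambda_m'$ such that the $t^{-a_i}s_i$ form a basis of $\Lambda_m$. Put $w_m=\sum a_i$, so that $\det\Lambda'_m=t^{w_m}\det\Lambda_m$.

The Knudsen–Mumford expansion gives a number $w$ with
$$w_m=\frac{w}{24}m^4+O(m^3),\qquad\operatorname{ord}^{\lambda'}_0(s)=\operatorname{ord}_0^\lambda(s)+kw.$$
We must show $w\le0$.

Fix a rational $c\in(0,1)$. The divisor $D_m=\frac1{mn_m}\sum\operatorname{div}_{\mathcal X'}(s_i)$ restricts to an $m$-basis type divisor on $\mathcal X_0'$. K-semistability gives $\lim_m\delta_m(\mathcal X'_0)=\delta(\mathcal X'_0)\ge1$ [BJ]. So $(\mathcal X'_0,cD_m|_{\mathcal X'_0})$ is klt for $m\gg0$.

Take a general $u\in\Lambda'_r$. By Bertini's theorem and inversion of adjunction, the pair
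$$\Big(\mathcal X',\ \mathcal X'_0+cD_m+\tfrac{1-c}{r}\operatorname{div}_{\mathcal X'}(u)\Big)$$
is log canonical.

The same sections define a sub-pair on $\mathcal X$. The two are crepant birational, since a common multiple of each boundary is minus the divisor of the same rational pluricanonical form. So the coefficient of $\mathcal X_0$ in this sub-pair is at most 1:
$$1+\frac{c\,w_m}{mn_m}+\frac{1-c}{r}\operatorname{ord}_{\mathcal X_0}(u)\le1.$$

Choose $A$ with $t^A\Lambda_r'\subset\Lambda_r$. It is independent of $m$ and $c$, and $\operatorname{ord}_{\mathcal X_0}(u)\ge-A$. Therefore
$$\frac{w_m}{mn_m}\le\frac{(1-c)A}{cr}\qquad(m\gg0).$$
Letting $m\to\infty$ and then $c\to1$ gives $w\le0$. ∎

**Proposition 5.3.** *Let $\mathcal X\to T$ be a family of smooth $V_{22}$ over a pointed curve. Let $\mathcal X'\to T$ be a family isomorphic to $\mathcal X$ over $T\setminus0$. If $\mathcal X'_0$ is K-semistable, then it is a smooth $V_{22}$.*

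*Proof.* Both families define maps $T\to\mathcal M$, and the two pullbacks of $\sigma$ agree over $T\setminus0$. By Proposition 5.1 and Lemma 5.2,
$$0\le\operatorname{ord}_0^{\lambda'}(\sigma)\le\operatorname{ord}^\lambda_0(\sigma)=0.$$
So $\sigma$ does not vanish at $\mathcal X'_0$, which is therefore smooth. ∎

## 6. Proof of Theorem A

We first show that $N^\circ$ is affine. For a skew form $\omega$ and $u\in V$, write $\omega(u)=\omega(u,\cdot)\in V^*$.

Let $N_1\subset N$ be the set of nets containing a nonzero form of rank at most 4. Let $N_2\subset N$ be the set of nets $\langle\omega_1,\omega_2,\omega_3\rangle$ for which the system
$$\omega_i(u_j)=\omega_j(u_i)\qquad(1\le i<j\le3)\tag{7}$$
has a nonzero solution $(u_1,u_2,u_3)\in V^3$. Viewing a solution as the linear map $\Pi\to V$, $\omega_i\mapsto u_i$, shows that this condition does not depend on the basis.

**Lemma 6.1.** *We have $N\setminus N^\circ=N_1\cup N_2$. This set is the zero locus of an $\mathrm{SL}(V)$-invariant section of an ample line bundle.*

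*Proof.* We use two observations.

- A skew form on $V$ with two independent kernel vectors has rank at most 4.
- A pencil with a common kernel vector $u$ contains a form of rank at most 4, because the Pfaffian on $V/\mathbb Cu$ has a zero on the pencil.

The scheme $X_\Pi$ is the zero locus of a section of a rank 9 bundle on $\operatorname{Gr}(3,V)$. It is nonempty for general $\Pi$, hence for all $\Pi$. So $\Pi\notin N^\circ$ exactly when the derivative of this section fails to be onto at some $U\in X_\Pi$.

The derivative sends $\varphi\in\operatorname{Hom}(U,V/U)$ to the functional
$$\omega\otimes(a\wedge b)\mapsto\omega(\varphi a,b)+\omega(a,\varphi b)$$
on $\Pi\otimes\Lambda^2U$. In suitable bases, a nonzero tensor in $\Pi\otimes\Lambda^2U$ has the form $\sum_i\epsilon_i\,\omega_i\otimes(u_{i+1}\wedge u_{i+2})$. Here indices are taken mod 3, and $\epsilon$ is $(1,0,0)$, $(1,1,0)$ or $(1,1,1)$. This tensor annihilates the image of the derivative exactly when
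$$\epsilon_i\,\omega_i(u_j)=\epsilon_j\,\omega_j(u_i)\quad\text{for all }i,j.\tag{8}$$

In the first case, $\omega_1(u_2)=\omega_1(u_3)=0$. In the second, $\omega_1(u_3)=\omega_2(u_3)=0$. Both give $\Pi\in N_1$. The third case gives $\Pi\in N_2$.

Conversely, suppose $\omega_1\in\Pi$ is nonzero of rank at most 4. Choose a three-dimensional $K\subset\ker\omega_1$. Every element of $\Lambda^2K$ is decomposable, so there are independent $u_2,u_3\in K$ with $\omega_2(u_2,u_3)=\omega_3(u_2,u_3)=0$. The four linear forms $\omega_i(u_j)$ with $i,j\in\{2,3\}$ vanish on some three-dimensional space $U$ containing $u_2,u_3$. Then $U\in X_\Pi$, and (8) holds with $\epsilon=(1,0,0)$.

Now suppose $\Pi\in N_2\setminus N_1$, and take a nonzero solution of (7).

- If it has rank 1, arrange $u_2=u_3=0$. Then $\omega_2(u_1)=\omega_3(u_1)=0$.
- If it has rank 2, arrange $u_3=0$. Then $\omega_3(u_1)=\omega_3(u_2)=0$.

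Both contradict $\Pi\notin N_1$. So the $u_i$ span a three-dimensional space $U$. The tensor $\omega_i(u_j,u_l)$ is symmetric in $i,j$ and skew in $j,l$, so it is zero. Thus $U\in X_\Pi$, and (8) holds with $\epsilon=(1,1,1)$. This proves the equality.

The forms of rank at most 4 make up an irreducible variety of codimension 3 in $\mathbb P(\Lambda^2V^*)$, and $N_1$ is its Chow hypersurface. The set $N_2$ is cut out by a $21\times21$ determinant, which is not identically zero because $N^\circ\neq\emptyset$. The last assertion follows, since $\operatorname{Pic}N=\mathbb Z$ and $\mathrm{SL}(V)$ has no nontrivial characters. ∎

Consequently $N^\circ$ is affine and all its points are GIT semistable. A point of $N^\circ$ is polystable exactly when its orbit is closed in $N^\circ$. Let $q:N^\circ\to N^\circ/\!/\mathrm{SL}(V)$ be the affine quotient.

**Lemma 6.2.** *Let $\Pi\in N^\circ$, and let $\Pi_0$ lie in the unique closed orbit of $q^{-1}(q(\Pi))$. Then $X_\Pi$ has a special test configuration with central fibre $X_{\Pi_0}$ and Futaki invariant zero. In particular, K-semistability of $X_\Pi$ depends only on $q(\Pi)$.*

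*Proof.* By the Hilbert–Mumford criterion, a one-parameter subgroup takes $\Pi$ to a limit in the orbit of $\Pi_0$. This gives the test configuration.

Its natural compactification $\overline{\mathcal X}\to\mathbb P^1$ has only smooth fibres. Its Futaki invariant is a positive multiple of $-(-K_{\overline{\mathcal X}/\mathbb P^1})^4$, which is zero by Theorem C. By (K1) and (K4), $X_\Pi$ is K-semistable if and only if $X_{\Pi_0}$ is. ∎

*Proof of Theorem A.* (1) The K-semistable locus in the irreducible variety $N^\circ$ is open, and it is nonempty by [Do]. Choose a smooth pointed curve $a:(T,0)\to(N^\circ,\Pi)$ such that $X_{a(t)}$ is K-semistable for $t\ne0$.

By (K2), after a finite base change the punctured family has a K-semistable filling $\mathcal X'$. By Proposition 5.3, $\mathcal X'_0$ is smooth. By (M), after shrinking $T$ the family $\mathcal X'$ comes from a map $a':T\to N^\circ$.

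For $t\neq0$ the nets $a(t)$ and $a'(t)$ lie in the same orbit. Hence $q\circ a=q\circ a'$, and in particular $q(\Pi)=q(a'(0))$. Since $X_{a'(0)}$ is K-semistable, Lemma 6.2 shows that $X_\Pi$ is K-semistable.

By (K3), $X_\Pi$ has a special test configuration with K-polystable central fibre $X_0$. Away from $0$ it is isomorphic to the constant family. So $X_0$ is smooth by Proposition 5.3.

(2) Suppose $\Pi$ is polystable. By (M), the test configuration just constructed comes, near $0$, from a map to $N^\circ$. All points other than $0$ map into the orbit of $\Pi$, which is closed. Hence $X_0\cong X_\Pi$, and $X_\Pi$ is K-polystable.

Conversely, suppose $X_\Pi$ is K-polystable. Then the test configuration in Lemma 6.2 is a product, so $X_\Pi\cong X_{\Pi_0}$. By (M), $\Pi$ lies in the closed orbit of $\Pi_0$.

(3) This follows from (2), (K5) and the description of $\operatorname{Aut}X_\Pi$ in (M). ∎

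## 7. Proof of Theorem B

The correspondence between nets and quartics is due to Mukai [Mu] and Schreyer [Sc]. We recall it and check that it preserves stability.

Let $A=\mathbb C^3$ and $S=\operatorname{Sym}A^*$. Let $\widetilde N\subset A^*\otimes\Lambda^2V^*$ be the open set of skew $7\times7$ matrices of linear forms that have rank 6 at every nonzero point of $A$. It has dimension 63 and is a $\mathrm{GL}(A)$-torsor over $N\setminus N_1$.

By Buchsbaum–Eisenbud [BE], the seven $6\times 6$ Pfaffians of $M\in\widetilde N$ generate a Gorenstein ideal $I$, and $S/I$ has the minimal resolution
$$0\to S(-7)\to S(-4)^7\xrightarrow{M}S(-3)^7\to S.$$
So $S/I$ has Hilbert function $(1,3,6,3,1)$.

By Macaulay duality, $I$ is the apolar ideal of a quartic $f_M\in\operatorname{Sym}^4A$, determined up to scalar by the hyperplane $I_4\subset S_4$. Since $I_2=0$, the catalecticant determinant of $f_M$ is nonzero. We obtain a morphism
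$$\phi:\widetilde N\to\mathcal Q=\{\mathrm{Cat}\ne0\}\subset\mathbb P^{14}$$
that is $\mathrm{GL}(A)$-equivariant and $\mathrm{GL}(V)$-invariant. For $X=X_\Pi$, the quartic $F_X$ is $\{f_M=0\}$, where $M$ is any matrix representing $\Pi$.

**Lemma 7.1.** *The morphism $\phi$ is flat and surjective, and its fibres are the $\mathrm{GL}(V)$-orbits.*

*Proof.* Let $f\in\mathcal Q$. Its apolar algebra is Gorenstein with Hilbert function $(1,3,6,3,1)$. By [BE], the apolar ideal has a minimal Pfaffian resolution, with generators in degrees $d_i$ and relations in degrees $7-d_i$.

The ideal contains no conics, so $d_i\ge3$. Minimality then gives $7-d_i\ge4$. Hence all $d_i$ equal 3, and there are $10-3=7$ generators. So $f$ lies in the image of $\phi$.

Suppose $\phi(M)=\phi(M')$. By uniqueness of minimal resolutions, $M'=J_1MJ_2$ with constant invertible matrices $J_1,J_2$. After replacing $M'$ by a congruent matrix, we may assume $M'=MJ$. Skew-symmetry gives $J^{\mathsf T}M=MJ$. Choose a square root $J_0$ of $J$ that is a polynomial in $J$. Then $J_0^{\mathsf T}M=MJ_0$, so $M'=J_0^{\mathsf T}MJ_0$.

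Thus the fibres are orbits, and have dimension at most 49. They also have dimension at least $63-14=49$. An equidimensional morphism between smooth varieties is flat. ∎

Both maps $\widetilde N\to N\setminus N_1$ and $\widetilde N\to\mathcal Q$ are therefore flat and surjective, with orbits as fibres. They induce a bijection between $\mathrm{SL}(V)$-orbits in $N\setminus N_1$ and $\mathrm{SL}(A)$-orbits in $\mathcal Q$. This bijection preserves closedness and codimension.

Both open sets are nonvanishing loci of invariants, so their closed orbits are exactly their polystable orbits. On both sides, the stabilizer is finite exactly when the orbit has codimension $6=54-48=14-8$. Hence $\Pi$ is polystable, or stable, if and only if $F_X$ is.

By the classical GIT of plane quartics [MFK, Chapter 4, §2], a quartic is stable exactly when it has at worst nodes and ordinary cusps. The strictly polystable quartics are those equivalent to $(xz-y^2)(xz-cy^2)=0$ with $c\in\mathbb C$. Theorem B now follows from Theorem A. ∎

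## References

- [ACC] C. Araujo et al., *The Calabi problem for Fano threefolds*, LMS Lecture Note Series 485, 2023.
- [AZ] H. Abban, Z. Zhuang, *Seshadri constants and K-stability of Fano manifolds*, Duke Math. J. 172 (2023).
- [BE] D. Buchsbaum, D. Eisenbud, *Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3*, Amer. J. Math. 99 (1977).
- [BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).
- [BKM] A. Bayer, A. Kuznetsov, E. Macrì, *Mukai models of Fano varieties*, arXiv:2501.16157.
- [BX] H. Blum, C. Xu, *Uniqueness of K-polystable degenerations of Fano varieties*, Ann. of Math. 190 (2019).
- [CKSZ] I. Cheltsov, A.-S. Kaloghiros, R. Śmiech, J. Zhao, *Degenerations of elliptic quartics and K-moduli of Fano threefolds*, arXiv:2608.30855.
- [CS] I. Cheltsov, C. Shramov, *Kähler–Einstein Fano threefolds of degree 22*, J. Algebraic Geom. 32 (2023).
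- [DK] E. Denisova, A.-S. Kaloghiros, *On K-stability of one-nodal prime Fano threefolds of genus 12*.
- [Do] S. Donaldson, *Kähler geometry on toric manifolds, and some other manifolds with large symmetry*, Handbook of Geometric Analysis 1, 2008.
- [Fu] K. Fujita, *On Fano threefolds of degree 22 after Cheltsov and Shramov*.
- [GG] S. Gorchinskiy, V. Guletskii, *Motives and representability of algebraic cycles on threefolds over a field*, J. Algebraic Geom. 21 (2012).
- [KLPZ] A.-S. Kaloghiros, Y. Liu, A. Petracci, J. Zhao, *The boundary of K-moduli of prime Fano threefolds of genus twelve*, arXiv:2603.29827.
- [Ku] A. Kuznetsov, *Derived categories of families of Fano threefolds*, arXiv:2202.12345.
- [LWX] C. Li, X. Wang, C. Xu, *Algebraicity of the metric tangent cones and equivariant K-stability*, J. Amer. Math. Soc. 34 (2021).
- [LXZ] Y. Liu, C. Xu, Z. Zhuang, *Finite generation for valuations computing stability thresholds and applications to K-stability*, Ann. of Math. 196 (2022).
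- [MFK] D. Mumford, J. Fogarty, F. Kirwan, *Geometric invariant theory*, 3rd ed., Springer, 1994.
- [Mu] S. Mukai, *Fano 3-folds*, in LMS Lecture Note Series 179, 1992.
- [Na] Y. Namikawa, *Smoothing Fano 3-folds*, J. Algebraic Geom. 6 (1997).
- [Pr] Yu. Prokhorov, *Singular Fano threefolds of genus 12*, Sb. Math. 207 (2016).
- [Q] *Kähler–Einstein metrics on quartic hypersurfaces*, arXiv:2611.38927.
- [Sc] F.-O. Schreyer, *Geometry and algebra of prime Fano 3-folds of genus 12*, Compositio Math. 127 (2001).
- [Ti] G. Tian, *Kähler–Einstein metrics with positive scalar curvature*, Invent. Math. 130 (1997).
- [Xu] C. Xu, *K-stability of Fano varieties*, Cambridge University Press, 2025.
- [Xu21] C. Xu, *K-stability of Fano varieties: an algebro-geometric approach*, EMS Surv. Math. Sci. 8 (2021).
- [XZ] C. Xu, Z. Zhuang, *Open problems in K-stability of Fano varieties*, arXiv:2601.15576.
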